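\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\init}{in}

\begin{document}

\title{Divisorial contractions to smooth points in higher dimensions}
\author{Claude}
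\date{Autonomous unpublished manuscript}

\begin{abstract}
  Kawakita proved that every threefold divisorial contraction to a smooth point is a weighted blowup. We show that this fails in each higher dimension, even if one may first re-embed the smooth point in an affine space of any fixed dimension. We also prove a sharp substitute: the exceptional divisor is always birational to the product of a line and a uniruled variety. For fourfolds it is therefore birational to $C\times\P^2$ for a curve $C$, and every hyperelliptic curve occurs.
\end{abstract}

\maketitle

\section{Introduction}

Divisorial contractions are among the elementary steps of the minimal model program and of the Sarkisov program, and applications often require a list of all those with a given center. For threefolds, Kawakita~\cite{Kaw01} showed that a contraction to a smooth point is a weighted blowup. The known lists for singular points also consist of weighted blowups, taken in an ambient space of dimension at most five; see the summary in Chen, Chen \& Chen~\cite{CCC}. In higher dimensions even the case of a smooth point is understood only under extra hypotheses. See Sankaran \& Santos~\cite{SS} and Guerreiro~\cite{Gue} for toric contractions, and Andreatta~\cite{And} for contractions of large nef value. We ask how much of Kawakita's theorem survives without such hypotheses. We work over $\C$ and use the following terms.

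\begin{defn}
  Let $P$ be a point of a smooth variety $X$ of dimension $n$. A \emph{divisorial contraction to $P$} is a projective birational morphism $\pi:Y\to X$ such that $Y$ is $\Q$-factorial and terminal, $-K_Y$ is $\pi$-ample, and the exceptional locus is a prime divisor $E$ with $\pi(E)=P$. Its \emph{discrepancy} is the integer $a$ in
  \[
    K_Y=\pi^*K_X+aE.
  \]
  We call $\pi$ a \emph{weighted blowup in $\C^M$} if, for some closed analytic embedding of germs $(X,P)\subseteq(\C^M,0)$ and some positive integer weights on the coordinates, $Y$ is over this germ the strict transform of $X$ under the weighted blowup of $\C^M$. Ordinary weighted blowups are the case $M=n$.
\end{defn}

In dimension three, then, $M=3$ suffices and $E$ is rational. We will see that no value of $M$ suffices in any higher dimension, and that the rationality of $E$ is the first case of a bound that is sharp in every dimension. The bound concerns the maximal rationally connected (MRC) quotient of a smooth projective model of $E$.

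\begin{main}
  Let $n\geq3$.
  \begin{itemize}
    \item[(1)] The exceptional divisor $E$ of a divisorial contraction to a smooth point of an $n$-fold is birational to $Z\times\P^1$ with $Z$ uniruled. Hence its MRC quotient has dimension at most $n-3$. If $n=4$, then $E$ is birational to $C\times\P^2$ for a curve $C$.
  \end{itemize}
  Now let $n\geq4$ and consider divisorial contractions to $0\in\A^n$.
  \begin{itemize}
    \item[(2)] For every irreducible double cover $V$ of $\P^{n-3}$, there is one with $E$ birational to $V\times\P^2$. So the bound in \textup{(1)} is sharp, and for $n=4$ every hyperelliptic curve occurs as $C$.
    \item[(3)] For every $M$, there is one that is not a weighted blowup in $\C^M$.
    \item[(4)] Those of discrepancy $n$ correspond bijectively to the irreducible hypersurfaces $Z\subset\P^{n-1}$ of degree at most $n-2$, and $E$ is birational to $Z\times\P^1$. Only the hyperplanes give ordinary weighted blowups.
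  \end{itemize}
\end{main}

The closest earlier examples that we know of are three-dimensional. Kudryavtsev~\cite{Kud} constructed non-toric blowups of a smooth point, none of which is terminal, and Stepanov~\cite{Ste} described non-rational divisors of discrepancy one over singular terminal points. Section~2 deduces part (1) from an extension theorem of Takayama. Section~3 builds the contractions in the other three parts from generating sequences of valuations.

\section{On exceptional divisors of contractions}

We identify a prime divisor $F$ over $X$ with its valuation $u=\ord_F$. We write $A(u)$ for its log discrepancy over $X$, and we set $A(cu)=cA(u)$ for $c>0$. In the notation above, the log discrepancy of $u$ over $Y$ is $A(u)-a\,u(E)$. Since $Y\setminus E$ is smooth, $Y$ is terminal exactly when
\begin{equation}\label{terminal}
  A(u)-a\,u(E)>1\quad\text{for every prime divisor $u\neq\ord_E$ centered at $P$.}
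\end{equation}
For threefolds this condition is very restrictive.

\begin{thm}[Kawakita's Theorem \cite{Kaw01}]
  A divisorial contraction to a smooth point of a threefold is, in suitable local coordinates, the weighted blowup with weights $(1,b,c)$ for coprime positive integers $b$ and $c$.
\end{thm}

The next example is elementary and may be familiar to experts. It shows what changes in dimension four, and also why some restriction on $E$ should remain.

\begin{ex}
  Blow up the origin of $\A^4$, and then blow up a smooth surface $Z$ of degree $d$ in the exceptional $\P^3$. The strict transform of this $\P^3$ has normal bundle $\O(-d-1)$, and it contracts to a quotient singularity of type $\frac1{d+1}(1,1,1,1)$. The remaining exceptional divisor is a cone over $Z$. For $d=2$ the singularity is terminal, and we have a divisorial contraction that is not an ordinary weighted blowup (see Lemma~\ref{discrepancy}). For $d\geq4$ the surface $Z$ is not uniruled, but then the singularity is not even canonical.
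\end{ex}

We will detect uniruledness by trying to extend pluricanonical forms. This use of extension theorems is due to Takayama~\cite{Tak08}, who applied it to stable base loci. We need the following case of his extension theorem; another proof is in Ein \& Popa~\cite{EP}.

\begin{thm}[{\cite[Theorem~4.1]{Tak06}}]\label{extension}
  Let $S$ be a smooth prime divisor on a smooth projective variety $W$. Let $L$ be an integral divisor with $L\sim_\Q H+B$, where $H$ is an ample $\Q$-divisor, $B$ is an effective $\Q$-divisor whose support does not contain $S$, and $(S,B|_S)$ is klt. Then for every $m\geq1$ the restriction map
  \[
    H^0\bigl(W,m(K_W+S+L)\bigr)\to H^0\bigl(S,m(K_S+L|_S)\bigr)
  \]
  is surjective.
\end{thm}

The sections to be extended will come from the next lemma.

\begin{lem}\label{sections}
  Let $g:S\to Z$ be a surjective morphism of projective varieties with $S$ smooth, $Z$ not uniruled, and general fiber $\Gamma\cong\P^1$. Let $\Delta$ be a big effective $\Q$-divisor such that $(S,\Delta)$ is klt and $(K_S+\Delta)\cdot\Gamma\geq0$. Then a positive multiple of $K_S+\Delta$ has a nonzero section.
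\end{lem}
\begin{proof}
  Since $\Delta$ is big, the non-vanishing theorem \cite[Theorem~D]{BCHM} reduces us to showing that $K_S+\Delta$ is pseudo-effective. Suppose it is not. By \cite[Corollary~1.3.3]{BCHM}, there is a $(K_S+\Delta)$-minimal model program $S=S_0\dashrightarrow\cdots\dashrightarrow S_r$ ending in a Mori fiber space. Let $c_i$ be the extremal contraction of $S_i$, so that $c_r$ is the fibration. Take $\Gamma=g^{-1}(z)$ with $z$ very general. No rational curve of $Z$ passes through $z$.

  Assume that $S\dashrightarrow S_i$ is an open immersion on $g^{-1}(U)$ for some open neighborhood $U$ of $z$, as is the case for $i=0$. The exceptional locus of $c_i$ is covered by rational curves that $c_i$ contracts \cite[Theorem~1]{Kmt}, and by specialization each of its points lies on such a curve. If one of these curves met $\Gamma$, its image in $Z$ would be the point $z$, so it would equal $\Gamma$. This is impossible because $(K_S+\Delta)\cdot\Gamma\geq0$. Hence the exceptional locus of $c_i$ misses $\Gamma$. If $i<r$, then the properness of $g$ lets us shrink $U$ so that the assumption holds for $i+1$. For $i=r$ we have a contradiction, since the exceptional locus is then all of $S_r$.
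\end{proof}

\begin{thm}\label{uniruled}
  Let $\pi:Y\to X$ be a divisorial contraction to a smooth point $P$, with $n=\dim X\geq3$. Then its exceptional divisor $E$ is birational to the product of $\P^1$ and a uniruled variety.
\end{thm}
\begin{proof}
  The statement is local at $P$, so we may assume that $X$ is projective. Blow up the center of $\ord_E$ repeatedly. After finitely many steps the center becomes a divisor \cite[Lemma~2.45]{KM}, and each variety in this tower is smooth at the generic point of the center. Stop just before the last step and resolve the singularities without changing the smooth locus. We obtain a smooth projective $X'\to X$ and a subvariety $Z\subset X'$ of codimension $c\geq2$ such that $\ord_E$ is the order of vanishing along $Z$. Thus $E$ is birational to $Z\times\P^{c-1}$. If $c\geq3$ we are done. So assume that $c=2$ and, for a contradiction, that $Z$ is not uniruled.

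  The variety $Z$ has positive dimension and maps to $P$. As $X$ is smooth, $Z$ lies in a prime divisor $D\subset X'$ that is exceptional over $X$. Choose a smooth projective $W$ with birational morphisms $\rho:W\to X'$ and $\sigma:W\to Y$ such that the exceptional locus of $\mu:W\to X$ is a simple normal crossings divisor $\sum F_i$. Write
  \[
    K_W=\mu^*K_X+\sum a_iF_i,\qquad\rho^*D=\sum e_iF_i,\qquad\sigma^*E=\sum\varphi_iF_i.
  \]
  Since $K_{X'/X}\geq D$, we have $a_i\geq e_i$. One of the $F_i$ is the strict transform of $E$, which we again call $E$. For all the others $a_i>a\varphi_i$, because $Y$ is terminal.

  The divisor $-\sigma^*E$ is $\mu$-nef, and there is an effective $\mu$-exceptional divisor whose negative is $\mu$-ample \cite[Lemma~2.62]{KM}. So there is a nonempty open set of vectors $(d_i)$ such that
  \[
    -\sum d_iF_i\text{ is $\mu$-ample},\qquad d_i>a\varphi_i\text{ for all }i,\qquad d_i<a_i\text{ if }F_i\neq E.
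  \]
  Pick a rational vector in this set for which the positive numbers
  \[
    t_i=\frac{1+a_i-e_i}{d_i}
  \]
  are pairwise distinct. Let $I=\{i\mid Z\subseteq\rho(F_i)\}$ and $t=\min_{i\in I}t_i$. Number the divisors so that $t=t_0$, and put $S=F_0$.

  We claim that $\rho(S)=Z$. If $i\in I$ and $\rho(F_i)\neq Z$, then $\rho(F_i)$ is a divisor because $c=2$. In this case $e_i\leq1$ and $F_i\neq E$, so $t_i\geq a_i/d_i>1$. If instead $F_i=E$, then $i\in I$ and $e_i\geq1$, so $t_i\leq a/d_i<1$. This proves the claim. In particular, $e_0\geq1$.

  Put $b_i=e_i+td_i-a_i$. Then $b_0=1$, and $b_i<1$ for every other $i\in I$. Set
  \[
    B=\sum_{i\neq0}(b_i-\lfloor b_i\rfloor)F_i,\qquad G=\rho^*D-\sum_{i\neq0}\lfloor b_i\rfloor F_i.
  \]
  Choose a Cartier divisor $H_X$ on $X$ for which $H=\mu^*H_X-t\sum d_iF_i$ is ample, and let $L=H+B$. Comparing coefficients gives
  \begin{equation}\label{adjoint}
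    K_W+S+L=\mu^*(K_X+H_X)+G.
  \end{equation}
  So $L$ is integral. The pair $(S,B|_S)$ is klt, and Theorem~\ref{extension} applies.

  Let $S\to Z'\to Z$ be the Stein factorization of $\rho|_S$. Then $Z'$ is not uniruled, being finite over $Z$. The divisor $S$ is exceptional over the two-dimensional regular local ring $\O_{X',Z}$, so it arises from a sequence of point blowups of that ring. Its function field is therefore rational in one variable over a finite extension of $\C(Z)$. Hence a general fiber $\Gamma$ of $S\to Z'$ is isomorphic to $\P^1$. The curve $\Gamma$ is contracted by $\rho$, it misses $F_i$ for $i\notin I$, and it lies in no $F_i$ other than $S$. By \eqref{adjoint},
  \[
    (K_S+L|_S)\cdot\Gamma=-\sum_{i\in I,\ i\neq0}\lfloor b_i\rfloor\,(F_i\cdot\Gamma)\geq0.
  \]
  Apply Lemma~\ref{sections} with $\Delta$ the sum of $B|_S$ and a general effective $\Q$-divisor $\Q$-linearly equivalent to $H|_S$. It shows that $m(K_S+L|_S)$ has a nonzero section for some $m\geq1$. By Theorem~\ref{extension}, some member of $|m(K_W+S+L)|$ does not contain $S$.

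  On the other hand, $G$ is $\mu$-exceptional. So \eqref{adjoint} shows that every member $\Theta$ of this linear system equals $\mu^*\mu_*\Theta+mG$. Its coefficient along $S$ is at least $me_0>0$, a contradiction.
\end{proof}

\begin{rmk}
  For $n=3$ the theorem says that $E$ is rational, and the proof does not use Kawakita's classification. Smoothness of $X$ is what guarantees a model $X'$ on which $E$ has not yet appeared.
\end{rmk}

\section{The contractions in higher dimensions}

In this section $R=\C[x_1,\ldots,x_n]$, $X=\Spec R$, and $\fm$ is the ideal of the origin $P$. We will produce valuations by giving weights to the coordinates and to some further polynomials, and then verify \eqref{terminal}. Our lower bounds for log discrepancies rest on the fact that a form $\frac{dh_1}{h_1}\wedge\cdots\wedge\frac{dh_n}{h_n}$ has at most a simple pole along any prime divisor $u$. For algebraically independent $h_1,\ldots,h_n\in R$, this reads
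\begin{equation}\label{jacobian}
  A(u)\geq u(h_1)+\cdots+u(h_n)-u\bigl(\Jac(h_1,\ldots,h_n)\bigr).
\end{equation}

Let $g_1,\ldots,g_r\in\fm$ generate the algebra $R$, and give them positive integer weights $w_1,\ldots,w_r$. For $j\in\Z$, let $\fa_j$ be the span of the monomials in the $g_i$ of weight at least $j$. Let $J$ be the kernel of the map $\C[T_1,\ldots,T_r]\to R$ with $T_i\mapsto g_i$, and let $\init(J)$ be the ideal of its lowest weight forms. Then
\[
  G=\bigoplus_{j\geq0}\fa_j/\fa_{j+1}\cong\C[T_1,\ldots,T_r]/\init(J).
\]
The first two lemmas are standard; compare \cite[Sections~2 and~3]{CCC}.

\begin{lem}\label{prime}
  Suppose that $\init(J)$ contains a prime ideal $\fp$ such that $\C[T]/\fp$ has dimension $n$ and no $T_i$ lies in $\fp$. Then $G=\C[T]/\fp$, and $v(h)=\max\{j\mid h\in\fa_j\}$ defines a multiple of a prime divisor centered at $P$, with $v(g_i)=w_i$.
\end{lem}
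\begin{proof}
  The domain $\bigoplus_{j\in\Z}\fa_js^{-j}=\C[s,g_1/s^{w_1},\ldots,g_r/s^{w_r}]$ has dimension $n+1$, and $G$ is its quotient by $s$. So $\dim G=n$, which forces $\init(J)=\fp$. We have $\bigcap\fa_j=0$ because the $g_i$ lie in $\fm$. As $G$ is a domain, $v$ is a valuation. Its residue field is the function field of $\Proj G$, of transcendence degree $n-1$, so $v$ is divisorial.
\end{proof}

In this situation we divide the $w_i$ by their greatest common divisor, so that $v$ is a prime divisor. We then call $g_i\mapsto w_i$ a \emph{generating sequence} for $v$ and call $G$ the \emph{graded ring} of $v$. Put $Y_v=\Proj\bigoplus_{j\geq0}\fa_j$.

\begin{lem}\label{model}
  The variety $Y_v$ is normal and $\Q$-factorial. The exceptional locus of $\pi:Y_v\to X$ is a prime divisor $E$ over $P$ with $\ord_E=v$, and $-K_{Y_v}$ is $\pi$-ample. Thus $\pi$ is a divisorial contraction exactly when \eqref{terminal} holds. For a valuation $u$ centered at $P$,
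  \[
    u(E)=\min_i\frac{u(g_i)}{w_i}.
  \]
  If one of the $g_i$, call it $s$, has weight $1$, then
  \[
    U_s=\Spec\C[s,g_1/s^{w_1},\ldots,g_r/s^{w_r}]
  \]
  is an open subset of $Y_v$ on which $E$ is cut out by $s$. It contains the center of every $u$ with $u(E)=u(s)$.
\end{lem}
\begin{proof}
  The algebra $\bigoplus_{j\geq0}\fa_j$ is finitely generated, and it is normal because the $\fa_j$ are the valuation ideals of $v$. For sufficiently divisible $\ell$, the variety $Y_v$ is the blowup of the $\fm$-primary ideal $\fa_\ell$. If a monomial in the $g_i$ has weight greater than $j$, then its $k$-th power lies in $\fm\fa_{kj}$ for $k\geq\max w_i$. So $\bigoplus\fa_j/\fm\fa_j\to G$ has nilpotent kernel, and the reduced fiber over $P$ is the prime divisor $E=\Proj G$. Its local ring consists of the fractions $h/h'$ with $v(h)\geq v(h')$, so $\ord_E=v$.

  It follows that $\fa_\ell\cdot\O_{Y_v}=\O_{Y_v}(-\ell E)$. Hence $E$ is $\Q$-Cartier and $-E$ is $\pi$-ample. So is $-K_{Y_v}$, since $a>0$. Every Weil divisor on $Y_v$ is the sum of a pullback from $X$ and a multiple of $E$, so $Y_v$ is $\Q$-factorial. Since $g_i^{\ell/w_i}\in\fa_\ell$, we have $u(\fa_\ell)=\ell\min_iu(g_i)/w_i$. Finally, $U_s$ is the chart of the blowup on which $s^\ell$ generates $\fa_\ell\cdot\O_{Y_v}$.
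\end{proof}

Our first valuations come from a monomial valuation by raising the value of one weighted homogeneous polynomial. Valuations of this shape, together with their discrepancies, appear in Thompson's formula for the multiplier ideals of a monomial space curve \cite{Tho}. Geometrically, one blows up a hypersurface in a toric exceptional divisor and then contracts that divisor, as in \cite{Kud}.

\begin{lem}\label{hypersurface}
  Give $x_1,\ldots,x_n$ positive integer weights $w_1=1,w_2,\ldots,w_n$. Let $f\in R$ be irreducible and weighted homogeneous of degree $d$, and not a scalar multiple of a variable. Then $x_i\mapsto w_i$, $f\mapsto d+1$ is a generating sequence for a prime divisor $v$ with graded ring $(R/(f))[t]$. Moreover:
  \begin{itemize}
    \item[(1)] $E$ is birational to $\{f(1,z_2,\ldots,z_n)=0\}\times\A^1$.
    \item[(2)] The discrepancy is $a=w_1+\cdots+w_n$.
    \item[(3)] The chart $U_{x_1}$ is terminal. So the inequality in \eqref{terminal} holds for every $u\neq v$ with $u(E)=u(x_1)$.
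  \end{itemize}
\end{lem}
\begin{proof}
  The relation $f(T_1,\ldots,T_n)-T_{n+1}$ has lowest weight form $f$, so Lemma~\ref{prime} applies. Put $s=x_1$, $z_i=x_i/s^{w_i}$, $t=f/s^{d+1}$ and $h=f(1,z_2,\ldots,z_n)$. The polynomial $h$ is irreducible, and
  \[
    U_s=\{st=h(z_2,\ldots,z_n)\}\subset\A^{n+1}.
  \]
  Setting $s=0$ gives (1). The canonical sheaf of $U_s$ is generated by $\omega=\frac{ds}{s}\wedge dz_2\wedge\cdots\wedge dz_n$, and $dx_1\wedge\cdots\wedge dx_n=s^{w_1+\cdots+w_n}\omega$. This gives (2).

  For (3), it is enough to consider a prime divisor $u$ centered in the singular locus of $U_s$. The image of its center in $\Spec\C[z_2,\ldots,z_n]$ lies in the singular locus of $\{h=0\}$, so it has codimension at least two. Near the generic point of this image, choose \'etale coordinates $z_2',\ldots,z_n'$ such that $z_2'$ and $z_3'$ vanish on it. Then $\omega$ is a unit times
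  \[
    z_2'\cdots z_n'\,\frac{ds}{s}\wedge\frac{dz_2'}{z_2'}\wedge\cdots\wedge\frac{dz_n'}{z_n'}.
  \]
  So the discrepancy of $u$ over $U_s$ is at least $u(z_2')+u(z_3')-1\geq1$.
\end{proof}

\begin{lem}\label{double}
  Let $n\geq4$ and $p=n-2$, and write $R=\C[x_1,\ldots,x_p,y,z]$. Let $h(x_1,\ldots,x_p)$ be a form of degree $2k\geq2$ that is not a square, and put $f=y^2-h$. Then the generating sequence
  \[
    x_1,\ldots,x_p\mapsto1,\qquad y,z\mapsto k,\qquad f\mapsto2k+1
  \]
  defines a divisorial contraction. Its exceptional divisor is birational to $V\times\P^2$, where $V$ is the double cover $y^2=h$ of $\P^{n-3}$.
\end{lem}
\begin{proof}
  Lemma~\ref{hypersurface} gives the birational type of $E$ and the discrepancy $a=p+2k$. Let $u\neq v$ be a prime divisor centered at $P$. Put $m=\min_iu(x_i)$, $\tau=u(f)$ and
  \[
    \lambda=u(E)=\min\left\{m,\frac{u(y)}{k},\frac{u(z)}{k},\frac{\tau}{2k+1}\right\}.
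  \]
  We must show that $A(u)-a\lambda>1$. If $\lambda=m$, this is Lemma~\ref{hypersurface}(3), after a permutation of the $x_i$. So assume $\lambda<m$.

  Applying \eqref{jacobian} to $(x_1,\ldots,x_p,y,z)$ and to $(x_1,\ldots,x_p,f,z)$ gives
  \[
    A(u)\geq pm+u(z)+\max\{u(y),\tau-u(y)\}\geq pm+u(z)+\lceil\tau/2\rceil.
  \]
  Since $p\geq2$, it follows that
  \begin{equation}\label{three}
    A(u)-a\lambda\geq2(m-\lambda)+\bigl(u(z)-k\lambda\bigr)+\bigl(\lceil\tau/2\rceil-k\lambda\bigr).
  \end{equation}
  On the right, the first term is positive, the second is nonnegative, and the third is at least $\lambda/2>0$. There are three cases.

  If $k\lambda$ is an integer, then the third term is at least $1$, and the sum exceeds $1$.

  If $\lambda\geq1$, then $m\geq2$, and the sum is at least
  \[
    2(m-\lambda)+\frac\lambda2=\frac m2+\frac32(m-\lambda)>1.
  \]

  In the remaining case $\lambda<1$ and $k\lambda\notin\Z$. The second condition forces $\lambda=\tau/(2k+1)$. Then $2u(z)\geq2k\lambda=\tau-\lambda>\tau-1$, so $u(z)\geq\tau/2$. The last two terms of \eqref{three} therefore add up to at least $\tau-2k\lambda=\lambda$, and the sum is at least $2(1-\lambda)+\lambda>1$.
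\end{proof}

\begin{lem}\label{discrepancy}
  Let $n\geq3$. Taking the center of $E$ on the blowup of $P$ gives a bijection from the divisorial contractions to $P$ of discrepancy $n$ to the irreducible hypersurfaces $Z\subset\P^{n-1}$ of degree at most $n-2$. The divisor $E$ is birational to $Z\times\P^1$, and the contraction is an ordinary weighted blowup exactly when $Z$ is a hyperplane.
\end{lem}
\begin{proof}
  Let $X_1$ be the blowup of $P$, with exceptional divisor $E_1=\P^{n-1}$. Let $v$ be a prime divisor centered at $P$ with $A(v)=n+1$. As $A(\ord_{E_1})=n$, the center $Z\subset E_1$ of $v$ has codimension $c\geq2$ in $X_1$. We have
  \[
    n+1=A_{X_1}(v)+(n-1)v(E_1)\geq c+n-1.
  \]
  So $c=2$ and $A_{X_1}(v)=2$. The only divisor of log discrepancy $2$ over a two-dimensional regular local ring is its order valuation. Hence $v$ is the order of vanishing along the hypersurface $Z\subset\P^{n-1}$. Since $Y=\Proj\bigoplus\pi_*\O_Y(-jE)$, a contraction of discrepancy $n$ is determined by $Z$, and $E$ is birational to $Z\times\P^1$.

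  Conversely, let $Z=\{f=0\}$ be irreducible of degree $d$. Choose linear coordinates in which $f$ is not a scalar multiple of a variable, and let $v$ be given by $x_i\mapsto1$, $f\mapsto d+1$. It has discrepancy $n$, and its center on $X_1$ lies in $Z$ because $v(f)>d$. By the first paragraph, the center is $Z$.

  It remains to decide when \eqref{terminal} holds. For $u=\ord_{E_1}$ it reads $n-nd/(d+1)>1$, that is, $d\leq n-2$. Assume this, and let $u\neq v$ be arbitrary. Put $m=\min_iu(x_i)$, so that $\lambda=u(E)=\min\{m,u(f)/(d+1)\}$. If $\lambda=m$, apply Lemma~\ref{hypersurface}(3). Otherwise $m-\lambda\geq1/(d+1)$, and \eqref{jacobian} gives
  \[
    A(u)-n\lambda\geq n(m-\lambda)\geq\frac{n}{d+1}>1.
  \]

  Finally, the ordinary weighted blowups of discrepancy $n$ are those with weights $(1,\ldots,1,2)$, and their centers on $X_1$ are the hyperplanes.
\end{proof}

\begin{cor}
  Every variety is stably birational to the exceptional divisor of a divisorial contraction to a smooth point.
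\end{cor}
\begin{proof}
  The variety is birational to a projective hypersurface $\{f=0\}$. Regard $f$ as a form in $n\geq\deg f+2$ variables and apply Lemma~\ref{discrepancy}.
\end{proof}

Each contraction so far is a weighted blowup in $\C^{n+1}$, by way of the graph of $f$. To get beyond any fixed number of extra coordinates, we use a second construction. Its input is in essence a Koll\'ar component over a smooth point, described by its graded ring as in Li \& Xu~\cite{LX}. When $v_0$ is a monomial valuation on the plane, it returns the $(1,b,c)$ blowups.

\begin{lem}\label{suspension}
  Let $g_i\mapsto w_i$ be a generating sequence for a prime divisor $v_0$ on $R_0=\C[x_1,\ldots,x_{n-1}]$. Assume that its graded ring $G_0$ is normal and has rational singularities. Then $g_i\mapsto w_i$, $s\mapsto1$ is a generating sequence for a prime divisor $v$ on $R_0[s]$ with graded ring $G_0[s]$, and $Y_v\to\A^n$ is a divisorial contraction. In the chart $U_s$, the divisor $E$ is Cartier and isomorphic to $\Spec G_0$.
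\end{lem}
\begin{proof}
  The weights define the valuation $v(\sum h_js^j)=\min_j(v_0(h_j)+j)$, where $h_j\in R_0$. Its graded ring is $G_0[s]$. As in the proof of Lemma~\ref{prime}, the divisor $D=\{s=0\}\subset U_s$ is $\Spec G_0$.

  Since $K_{U_s}\sim aD\sim0$, adjunction gives $K_D\sim0$. Rational singularities with Cartier canonical divisor are canonical \cite[Corollary~5.24]{KM}. So $(U_s,D)$ is plt near $D$, by inversion of adjunction \cite[Theorem~5.50]{KM}. This means that
  \begin{equation}\label{plt}
    A(u)-a\,u(s)>u(s)
  \end{equation}
  for every multiple $u$ of a prime divisor centered in $D$, except for the multiples of $v$.

  Now let $u\neq v$ be a prime divisor centered at $P$, and put $\lambda=u(E)$. If $\lambda=u(s)$, then $u$ is centered in $D$, and \eqref{plt} gives $A(u)-a\lambda>1$. So assume that
  \[
    \lambda=\min_i\frac{u(g_i)}{w_i}<u(s).
  \]
  Let $u_0$ be the restriction of $u$ to $R_0$. It is nontrivial, and its residue field has transcendence degree at least $n-2$. Hence $u_0=e\ord_F$ for a positive integer $e$ and a prime divisor $F$ on a resolution $X_0'\to\A^{n-1}$. On $X_0'\times\A^1$, the center of $u$ is $F\times\{0\}$. Therefore
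  \[
    A(u)\geq A(u_0)+u(s).
  \]
  Define $u'(\sum h_js^j)=\min_j(u_0(h_j)+\lambda j)$. This is the monomial valuation at $F\times\{0\}$ with rational weights $(e,\lambda)$, so $A(u')=A(u_0)+\lambda$. Also $u'(E)=\lambda=u'(s)$, so $u'$ is centered in $D$.

  If $u'\neq\lambda v$, then \eqref{plt} applied to $u'$ gives $A(u_0)>a\lambda$, and so $A(u)>a\lambda+1$. If $u'=\lambda v$, then $A(u_0)=a\lambda$. In this case $\lambda$ is a positive integer, because $u_0=\lambda v_0$ takes integer values. So $u(s)\geq2$ and $A(u)\geq a\lambda+2$. Thus \eqref{terminal} holds.
\end{proof}

To obtain graded rings with many generators, we raise the value of one binomial and then the value of a second. The passage from the resulting two-step filtration to a single valuation is the usual perturbation argument for initial ideals; compare \cite{LX}.

\begin{lem}\label{generators}
  For every $N\geq2$, there is a prime divisor on $\C[x,y,z]$ with a generating sequence whose graded ring is a normal toric ring of embedding dimension at least $N+1$ at its vertex.
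\end{lem}
\begin{proof}
  Put $f=xz-y^N$. By Lemma~\ref{hypersurface}, the assignment $y,z\mapsto1$, $x\mapsto N-1$, $f\mapsto N+1$ is a generating sequence for a valuation $v_1$ with graded ring
  \[
    G_1=\C[x,y,z,t]/(xz-y^N).
  \]
  This is the ring of invariants of $\mu_N$ acting on $Q=\C[\xi,\zeta,t]$ with characters $(1,-1,0)$, where $x=\xi^N$, $y=\xi\zeta$ and $z=\zeta^N$. The grading extends to $Q$ with $\deg\xi=(N-1)/N$, $\deg\zeta=1/N$ and $\deg t=N+1$. For $e=N^2+2N-1$, the binomial
  \[
    F=\xi t-\zeta^e
  \]
  is homogeneous and has character $1$. Filter $G_1$ by the homogeneous ideals $I_k=G_1\cap F^kQ$. Taking invariants is exact, so
  \[
    G_0=\bigoplus_{k\geq0}I_k/I_{k+1}\cong\bigl(\C[\xi,\zeta,t,\theta]/(\xi t-\zeta^e)\bigr)^{\mu_N},
  \]
  where $\theta$ is the class of $F$ and has character $1$. This is a normal toric domain of dimension three. The $N+1$ monomials $\xi^i\theta^{N-i}$, for $0\leq i\leq N$, are invariant. Their monomial factors involve only $\xi$ and $\theta$, so no proper nonconstant factor is invariant. They are therefore minimal generators of $G_0$.

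  It remains to realize $G_0$ as the graded ring of a valuation. A nonzero polynomial $g$ has a leading term $\bar g\in G_1$, which in turn has a leading term in $G_0$. Choose $g_1,\ldots,g_r\in(x,y,z)$, including $x$, $y$, $z$ and $f$, whose leading terms generate $G_0$. The ring $G_0$ is bigraded, by the degree in $G_1$ and by $k$. Give $T_i$ the bidegree $(d_i,k_i)$ of the leading term of $g_i$. The kernel $\fp$ of $\C[T]\to G_0$ is prime and contains no $T_i$. Fix finitely many bihomogeneous generators of $\fp$.

  Let $\Phi$ be one of them, of bidegree $(d,k)$. Then $\Phi(\bar g)$ is an element of $I_{k+1}$ of degree $d$. The leading terms generate $G_0$, and $I_l$ vanishes in degree $d$ for large $l$. Hence $\Phi(\bar g)=\Phi'(\bar g)$, where $\Phi'$ is a combination of monomials of bidegrees $(d,k')$ with $k'>k$. This says that $v_1(\Phi(g)-\Phi'(g))>d$. Since the $g_i$ include a generating sequence for $v_1$, we get
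  \[
    \Phi(g)-\Phi'(g)=\Phi''(g),
  \]
  where $\Phi''$ is a combination of monomials of bidegrees $(d'',k'')$ with $d''>d$ and $k''\geq0$.

  Now give $g_i$ the weight $Kd_i+k_i$, where the integer $K$ exceeds the second degree $k$ of every chosen generator $\Phi$. Then $\Phi$ is the lowest weight form of the relation $\Phi-\Phi'-\Phi''$. So $\fp\subseteq\init(J)$, and Lemma~\ref{prime} completes the proof.
\end{proof}

\begin{lem}\label{embedding}
  Suppose that a divisorial contraction $Y\to X$ to $P$ is a weighted blowup in $\C^M$. If $E$ is Cartier at a point $q\in E$, then the embedding dimension of $Y$ at $q$ is at most $M+1$.
\end{lem}
\begin{proof}
  Let $T_1,\ldots,T_M$ be the coordinates, and say that $q$ lies in the first toric chart of the weighted blowup of $\C^M$. The coordinate ring of this chart is generated by Laurent monomials in which only $T_1$ may have a negative exponent. On the chart, $T_1$ vanishes only along the exceptional divisor.

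  Let $s$ be a local equation of $E$ at $q$. For each $T_i$ that does not vanish identically on $Y$, write $T_i=s^{e_i}h_i$ near $q$, where $e_i$ is its order along $E$. The zero set of $h_1$ lies in $E$ and contains no branch of $E$, so $h_1$ is a unit. Each of the Laurent monomials above restricts either to zero or to $s^c$ times a monomial in $h_1^{\pm1}$ and the other $h_i$. Here $c\geq0$, since the restriction is holomorphic. So $s$ and the $h_i$ generate the analytic local ring of $Y$ at $q$.
\end{proof}

We can now assemble the statement from the introduction.

\begin{main}
  For $n\geq3$:
  \begin{itemize}
    \item[(1)] The exceptional divisor $E$ of a divisorial contraction to a smooth point of an $n$-fold is birational to $Z\times\P^1$ with $Z$ uniruled. Its MRC quotient has dimension at most $n-3$, and for $n=4$ it is birational to $C\times\P^2$ for a curve $C$.
  \end{itemize}
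  For $n\geq4$, among the divisorial contractions to $0\in\A^n$:
  \begin{itemize}
    \item[(2)] For every irreducible double cover $V$ of $\P^{n-3}$, there is one with $E$ birational to $V\times\P^2$.
    \item[(3)] For every $M$, there is one that is not a weighted blowup in $\C^M$.
    \item[(4)] Those of discrepancy $n$ correspond bijectively to the irreducible hypersurfaces $Z\subset\P^{n-1}$ of degree at most $n-2$, and $E$ is birational to $Z\times\P^1$. Only the hyperplanes give ordinary weighted blowups.
  \end{itemize}
\end{main}
\begin{proof}
  The first assertion of (1) is Theorem~\ref{uniruled}. The MRC quotient of $E$ is that of the uniruled $(n-2)$-fold $Z$, and a uniruled surface is birational to $C\times\P^1$.

  Every irreducible double cover of $\P^{n-3}$ is birational to one of the form $y^2=h$, so (2) is Lemma~\ref{double}. When $h$ is smooth of large degree, $V$ is of general type, and the bound in (1) is attained.

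  For (3), take the valuation of Lemma~\ref{generators} with $N=M+1$. Normal toric rings have rational singularities, and a polynomial ring over one is again normal and toric. So we may apply Lemma~\ref{suspension} a total of $n-3$ times. The result is a divisorial contraction $Y\to\A^n$ and a point $q$ at which $E$ is Cartier and has embedding dimension at least $M+2$. By Lemma~\ref{embedding}, it is not a weighted blowup in $\C^M$.

  Part (4) is Lemma~\ref{discrepancy}.
\end{proof}

\begin{rmk}
  We have not determined which non-hyperelliptic curves can occur as $C$ when $n=4$.
\end{rmk}

\begin{ex}[a curve of genus two]
  Let $R=\C[x_1,x_2,y,z]$ and $f=y^2-x_1^6-x_2^6$. Embed $\A^4$ in $\A^5$ as the graph $t=f$, and let $Y$ be its strict transform under the blowup that gives $(x_1,x_2,y,z,t)$ the weights $(1,1,3,3,7)$. This is the contraction of Lemma~\ref{double} with $k=3$. The charts of $x_1$ and $x_2$ are smooth, and
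  \begin{align*}
    K_Y&=\pi^*K_{\A^4}+8E, \\
    E&=\{y^2=x_1^6+x_2^6\}\subset\P(1,1,3,3,7), \\
    \text{the $z$-chart}&=\{st=y^2-x_1^6-x_2^6\}\big/\tfrac13(1,1,0,2,1)\quad\text{in }(x_1,x_2,y,s,t), \\
    \text{the $t$-chart}&=\A^4\big/\tfrac17(1,1,3,3).
  \end{align*}
  So $Y$ has exactly two singular points, both terminal, and $E$ is birational to $C\times\P^2$ for the genus two curve $C:y^2=1+x^6$.
\end{ex}

\end{document}
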